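\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\fg}{\mathfrak{g}}

\title{Homology below the rank for congruence subgroups of simple groups over a global field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

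Let $F$ be the function field of a curve over $\F_q$, let $p$ be its characteristic, and let $\cO_{\{v\}}$ be the ring of functions that are regular away from a place $v$. For a simple algebraic group $G$ over $F$, the arithmetic group $G(\cO_{\{v\}})$ and its congruence subgroups act on the Bruhat--Tits building $X$ of $G$ at $v$. One studies the quotients of $X$ in order to find presentations of these groups and to compute their homology.

For $G=\PGL_2$ the quotient is a graph. Over $\F_q(t)$ it was determined by Serre \cite[Chapter~II]{Ser} for $\deg v\leq 4$ and by K\"ohl, M\"uhlherr and Struyve \cite{KMS} for all $v$. Takahashi \cite{Tak} treated elliptic curves. In higher rank Soul\'e \cite{Sou} found the quotient for Chevalley groups over $\F_q[t]$, but few other cases are known; see \cite{ABS} for recent work. The main general result is due to Harder \cite{Har}: the reduced \emph{rational} homology of the quotient vanishes below the top degree. His proof is analytic and gives no information on torsion.

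In this note we prove an integral counterpart of Harder's theorem. It holds for all coefficients, for all isotropic groups, and over number fields as well. It says that, in degrees below the $F$-rank of $G$, a cohomology class of a congruence subgroup agrees with each of its conjugates on a smaller congruence subgroup. There are two consequences. First, for every curve, every place $v$ and every $n\geq 3$, we determine the $\Z[1/p]$-homology below the top degree of the quotient of $X$ by any proper principal congruence subgroup of $\SL_n(\cO_{\{v\}})$. Second, below the rank the mod $\ell$ Betti numbers and the logarithm of the torsion of principal congruence subgroups grow at most like a power of the \emph{logarithm} of the level (with $p$ inverted over function fields). The statements are in Section~\ref{examples}.

Some cases of the main theorem were known. With rational coefficients it follows from the theory of automorphic forms, cf.\ \cite{Har}, \cite{LS}. In degree one it is an abelian form of the centrality of the congruence kernel \cite{BMS}, \cite{Rag}. For $\SL_n$ with $n$ large compared to the degree, results of this type are due to Charney \cite{Cha} and to Calegari and Emerton \cite{CE}. In the whole range below the rank, the best growth estimates known to us are those of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} over number fields. They save a power of the level compared to the index.

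As in \cite{KMS}, strong approximation moves the problem to a second place $u$. We use the $u$-adic topology to cut small subcomplexes out of the Tits building of $G$ over $F$ (Section~\ref{basics}). These subcomplexes still detect cohomology below the rank. On the other hand, their chambers are so close together that a single root element lies, up to a congruence, in the unipotent radical of every stabilizer (Section~\ref{action}). Actions on Tits buildings and related complexes are also the basis of \cite{ABFG}, and of the vanishing theorems of Monod \cite{Mon} and of Bader and Sauer \cite{BS} for bounded and unitary cohomology. The consequences are derived in Section~\ref{quotient}, in part with an argument of Nesterenko and Suslin \cite{NS}.

The range is optimal in general. For split $G$ over a function field the $F$-rank is the dimension of $X$, and in that degree the cohomology comes from cusp forms \cite{Har}, which are not invariant under conjugation. For $\PGL_2$ these are the cycles in the quotient graphs. Our method needs rational parabolic subgroups, however. It says nothing about anisotropic groups, nor about the degrees between the $F$-rank and the sum of the local ranks when these differ.

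\section{Statement of the Main Result and examples}\label{examples}

Let $F$ be a global field, let $S$ be a finite non-empty set of places containing the archimedean ones, and let $\cO_S$ be the ring of $S$-integers. Let $G$ be an absolutely almost simple, simply connected $F$-group of $F$-rank $r\geq 1$.

Let $V$ be a finite set of places disjoint from $S$ and put $G_V:=\prod_{u\in V}G(F_u)$. Fix a compact open subgroup $K^V$ of the group of adelic points of $G$ outside $S\cup V$. Each compact open subgroup $K$ of $G_V$ defines a congruence subgroup $\Gamma_K:=G(F)\cap(K\times K^V)$. For an abelian group $M$ with trivial action put
$$\tH^i_V(M):=\varinjlim_K H^i(\Gamma_K,M),$$
where the limit is taken along the restriction maps. Conjugation induces an action of $G_V$ on this group, which we recall in Section~\ref{basics}.

\noindent{\bf Main Theorem.}
{\em For every abelian group $M$ and every $i<r$, the group $G_V$ acts trivially on $\tH^i_V(M)$.}

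For the consequences we fix an $F$-embedding $G\leq\GL_n$ and put $\Gamma:=G(F)\cap\GL_n(\cO_S)$. For a non-zero proper ideal $I$ of $\cO_S$ let $\Gamma(I)$ be the kernel of reduction modulo $I$.

\begin{cor}\label{cor:quotient}
Let $F$ have characteristic $p>0$, let $\Lambda:=\Z[1/p]$, and let $X$ be the product of the Bruhat--Tits buildings of $G$ at the places in $S$.
\begin{enumerate}
\item For $i<r$ the group $\Gamma$ acts trivially on $H_i(\Gamma(I)\backslash X,\Lambda)$. If $J\subseteq I$ has the same radical as $I$, then $\Gamma(J)\backslash X\to\Gamma(I)\backslash X$ induces an isomorphism on $H_i(-,\Lambda)$.
\item Let $\Gamma=\SL_n(\cO_S)$ with $n\geq3$, and let $\Phi(I)$ be the homotopy fibre of the map of plus constructions $B\SL_\infty(\cO_S)^+\to B\SL_\infty(\cO_S/I)^+$. Then
$$H_i(\Gamma(I)\backslash X,\Lambda)\cong H_i(\Phi(I),\Lambda)\qquad\text{for } i\leq n-2.$$
\end{enumerate}
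\end{cor}

The homotopy groups of $\Phi(I)$ in degrees $j\geq2$ are the relative $K$-groups $K_j(\cO_S,I)$. If $S$ is a single place, then $X$ has dimension $n-1$. The only remaining homology group of the quotient is then the top one, which is free.

\begin{cor}\label{cor:growth}
Assume one of the following.
\begin{itemize}
\item $F$ has characteristic $p>0$ and $\Lambda=\Z[1/p]$.
\item $F$ is a number field, $S$ is the set of archimedean places, $I$ is generated by a rational integer, and $\Lambda=\Z$.
\end{itemize}
Let $\omega$ be the number of prime ideals dividing $I$. There is a constant $c$, independent of $I$, such that for $i<r$ the $\Lambda$-module $H_i(\Gamma(I),\Lambda)$ is generated by at most $c\,\omega^{2i}$ elements and its torsion subgroup has exponent at most $|\cO_S/I|^c$.
\end{cor}

\paragraph{Example: a rational function field.}
Let $F=\F_q(t)$ and $S=\{v\}$ with $\deg v=d$, as in \cite{KMS}. Let $\Gamma=\SL_n(\cO_S)$ with $n\geq 3$, and let $I$ be any power of a prime of degree one. By the localization sequence for the projective line and the $K$-theory of finite fields \cite{Qui}, the group $\pi_{2j}(\Phi(I))\otimes\Lambda$ is cyclic of order $(q^{jd}-1)/(q^j-1)$ for $j\geq1$, and the odd homotopy groups vanish after inverting $p$.

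If $d=1$, it follows that $\Gamma(I)\backslash X$ has the $\Lambda$-homology of a wedge of $(n-1)$-spheres. For arbitrary $d$ the Hurewicz theorem gives
$$H_i(\Gamma(I)\backslash X,\Lambda)\cong\begin{cases}0,& i=1,\\ \Z/(1+q+\dots+q^{d-1}),& i=2,\ n\geq4,\\ 0,& i=3,\ n\geq5.\end{cases}$$

\paragraph{Example: the rational numbers.}
Let $\Gamma=\SL_n(\Z)$ and $i\leq n-2$. Then
$$\dim H_i(\Gamma(N),\F_\ell)=O\big((\log N)^{2i}\big),\qquad \log|H_i(\Gamma(N),\Z)_{\rm tors}|=O\big((\log N)^{2i+1}\big),$$
uniformly in the prime $\ell$. If $N$ runs through the prime powers, the mod $\ell$ Betti numbers are bounded and the order of the torsion is polynomial in $N$. For comparison, the index of $\Gamma(N)$ has order of magnitude $N^{n^2-1}$.

\section{Basics and Preliminaries}\label{basics}

\paragraph{The action of $G_V$.}
Since $G$ is isotropic, strong approximation \cite{Pra77} shows that $G(F)$ is dense in the adelic points of $G$ outside $S$. Let $g\in G_V$ and $\alpha\in H^i(\Gamma_K,M)$. Choose $\gamma\in G(F)\cap(gK\times K^V)$. Conjugation by $\gamma$ maps $\Gamma_K$ onto $\Gamma_{gKg^{-1}}$, and we let $g\alpha$ be the image of $\alpha$. This does not depend on $\gamma$, because inner automorphisms act trivially on cohomology.

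We obtain an action of $G_V$ on $\tH^i_V(M)$ which is \emph{smooth}, i.e., all stabilizers are open. If $K'$ is an open normal subgroup of $K$, then $\Gamma_K/\Gamma_{K'}\cong K/K'$, and $K$ acts on $H^i(\Gamma_{K'},M)$ through the usual action of this quotient.

For $u\in V$ the $G(F_u)$-module $\tH^i_V(M)$ is a direct limit of modules $\tH^i_{\{u\}}(M)$, taken over shrinking levels at the other places of $V$. It therefore suffices to prove the Main Theorem for $V=\{u\}$. We assume this until the end of Section~\ref{action} and write $\tH^i$ for $\tH^i_{\{u\}}(M)$.

\paragraph{The root group $Z$.}
We use the structure theory of isotropic groups as in \cite[\S21]{Bor}. Let $T$ be a maximal $F$-split torus, and let $P_0$ and $P_0^-$ be opposite minimal parabolic $F$-subgroups containing $T$, with unipotent radicals $U$ and $U^-$. Let $Z\leq U$ be the root group of the highest relative root. It is a non-trivial vector group over $F$ and is central in $U$. The highest root involves every simple root, so $Z$ lies in the unipotent radical of every proper parabolic $F$-subgroup containing $P_0$.

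Fix $t\in T(F)$ with $|a(t)|_u<1$ for all positive roots $a$. As $m\to\infty$, we have
\begin{equation}\label{contract}
t^mzt^{-m}\to1\quad (z\in U(F_u)),\qquad t^{-m}gt^{m}\to1\quad(g\in U^-(F_u)),
\end{equation}
uniformly on compact sets.

\begin{lemma}\label{smooth}
Let $A$ be a smooth $\Z[G(F_u)]$-module. Suppose there is an integer $c$ such that $(z_1-1)\cdots(z_c-1)A=0$ for all $z_1,\dots,z_c\in Z(F_u)$. Then $G(F_u)$ acts trivially on $A$.
\end{lemma}

\begin{proof}
As $G$ is simply connected and isotropic over $F_u$, the group $G(F_u)$ is generated by its root groups and is perfect \cite[Chapter~I, 1.5.6 and 2.3.1]{Mar}. By a theorem of Tits \cite{Pra82} its proper open subgroups are compact. Since $Z(F_u)$ is not compact, any $Z(F_u)$-fixed element of a smooth module is fixed by $G(F_u)$.

Put $A_0:=0$ and define $A_{j+1}$ by $A_{j+1}/A_j=(A/A_j)^{Z(F_u)}$. By induction each $A_j$ is a $G(F_u)$-submodule and $G(F_u)$ acts trivially on $A_{j+1}/A_j$. The hypothesis says that $A_c=A$. So the image of $G(F_u)$ in $\mathrm{Aut}(A)$ is nilpotent. Being perfect, it is trivial.
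\end{proof}

\paragraph{The Tits building and its big cell.}
Let $\Delta$ be the Tits building of $G$ over $F$. It has dimension $r-1$, and its simplices are the proper parabolic $F$-subgroups. Its chambers are the $F$-points of $G/P_0$, which we regard as points of the compact space $\cB:=(G/P_0)(F_u)$. Let $x_0$ and $x_0^-$ be the chambers $P_0$ and $P_0^-$, and let $\Sigma_0$ be the apartment containing both.

The orbit map $g\mapsto gx_0$ is an open immersion $U^-\to G/P_0$ over $F$. Hence the \emph{big cell} $\cC:=U^-(F_u)x_0$ is open in $\cB$. Its $F$-points are the chambers opposite $x_0^-$. By (\ref{contract}), the elements $t^{-m}$ contract every compact subset of $\cC$ to $x_0$.

For $\cU\subseteq\cB$ let $\Delta(\cU)$ be the subcomplex of $\Delta$ consisting of the chambers in $\cU$ and their faces.

\begin{lemma}\label{cone}
For every compact set $\cU\subseteq\cC$ there are a compact open set $\cU'$ with $\cU\subseteq\cU'\subseteq\cC$ and an $(r-2)$-connected subcomplex $Y$ with $\Delta(\cU)\subseteq Y\subseteq\Delta(\cU')$.
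\end{lemma}

\begin{proof}
We first find an apartment through $x_0$ inside the big cell. Being opposite a given chamber is a non-empty Zariski open condition on the irreducible variety $G/P_0$. The $F$-points of this variety are Zariski dense, because $U^-$ is an affine space and $F$ is infinite. So some chamber is opposite all chambers of $\Sigma_0$. It is opposite $x_0$, hence of the form $w^{-1}x_0^-$ with $w\in U(F)$. The apartment $\Sigma:=w\Sigma_0$ contains $x_0$, and all its chambers lie in $\cC$. Let $y:=wx_0^-$ be its chamber opposite $x_0$.

Choose a compact open subgroup $H$ of $wU^-(F_u)w^{-1}$ so small that it moves the finitely many chambers of $\Sigma$ only within $\cC$. The union $\mathcal W$ of their $H$-orbits is a compact subset of $\cC$. The group $H$ fixes $y$, and $Hx_0$ is a neighborhood of $x_0$ in $\cB$. If $hx_0$ is an $F$-point, then $h\in G(F)$, since the orbit map is an immersion over $F$. Therefore
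$$\Delta(Hx_0)\subseteq Y_0:=\bigcup_{h\in H\cap G(F)}h\Sigma\subseteq\Delta(\mathcal W).$$

The complex $Y_0$ is a union of apartments containing $y$, so it is $(r-2)$-connected by the argument of Solomon and Tits. Indeed, if one removes the interiors of the chambers opposite $y$, the rest of $Y_0$ contracts along unique geodesics to the barycenter of $y$. Thus $Y_0$ is homotopy equivalent to a wedge of $(r-1)$-spheres.

Now choose $m$ with $t^{-m}\cU\subseteq Hx_0$. Put $Y:=t^mY_0$, and let $\cU'$ be a compact open subset of $\cC$ containing $\cU\cup t^m\mathcal W$.
\end{proof}

\section{The action of $G(F_u)$ on $\tH^i$}\label{action}

\paragraph{A subcomplex that detects cohomology.}
Let $\cU_0\subseteq\cC$ be a compact open neighborhood of $x_0$. Repeated use of Lemma~\ref{cone} gives compact open sets
$$\cU_0\subseteq\cU_1\subseteq\dots\subseteq\cU_{r-1}\subseteq\cC$$
such that each inclusion $\Delta(\cU_j)\subseteq\Delta(\cU_{j+1})$ factors through an $(r-2)$-connected complex. Put $\Delta':=\Delta(\cU_{r-1})$, and write $\cU_{r-1}=\Omega x_0$ with $\Omega\subseteq U^-(F_u)$ compact.

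The stabilizer of a compact open subset of $\cB$ is open in $G(F_u)$. So we can choose a compact open subgroup $L$ of $G(F_u)$ that stabilizes every $\cU_j$. These choices remain fixed throughout the section.

For a group $\Pi$ acting on $\Delta'$ we write $H^i_\Pi(\Delta',M)$ for the cohomology of the Borel construction $(E\times\Delta')/\Pi$, where $E$ is a contractible free $\Pi$-CW complex.

\begin{prop}\label{detect}
For every subgroup $\Pi$ of $G(F)\cap L$ and every $i<r$, the natural map $H^i(\Pi,M)\to H^i_\Pi(\Delta',M)$ is injective.
\end{prop}

\begin{proof}
The group $\Pi$ acts on each $\Delta(\cU_j)$. We construct equivariant maps $f:E^{(j)}\to\Delta(\cU_j)$ on the skeleta of $E$ for $j\leq r-1$. For $j=0$ this is possible because the action on $E$ is free and $\Delta(\cU_0)$ is non-empty. Suppose $f$ is defined on $E^{(j)}$ with $j\leq r-2$. The boundary of a $(j+1)$-cell is mapped to a $j$-sphere in $\Delta(\cU_j)$, which is null-homotopic in $\Delta(\cU_{j+1})$. We extend $f$ over one cell in each orbit, and then equivariantly.

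The map $e\mapsto(e,f(e))$ lifts the inclusion $E^{(r-1)}/\Pi\to E/\Pi$ to $(E\times\Delta')/\Pi$. So a class in the kernel vanishes on the $(r-1)$-skeleton of $E/\Pi$. Restriction to this skeleton is injective in degrees $i\leq r-1$.
\end{proof}

\paragraph{The choice of the level.}
Let $Z_0$ be a compact subgroup of $Z(F_u)$, and let $K$ be a compact open subgroup of $G(F_u)$ normalized by $Z_0$. For $m\geq 0$ put
$$Z_m:=t^mZ_0t^{-m},\qquad K_m:=t^mKt^{-m}\cap L.$$

\begin{lemma}\label{level}
For large $m$ we have $Z_m\subseteq L$, and $gzg^{-1}\in zK_m$ for all $z\in Z_m$ and $g\in\Omega$.
\end{lemma}

\begin{proof}
By (\ref{contract}) the groups $Z_m$ shrink to $1$. As $\Omega$ is compact, for large $m$ all $z\in Z_m$ and all commutators $z^{-1}gzg^{-1}$ lie in $L$. Next write $z=t^mz_0t^{-m}$ and $g_m:=t^{-m}gt^m$. Then
$$t^{-m}(z^{-1}gzg^{-1})t^m=z_0^{-1}g_mz_0g_m^{-1}.$$
By (\ref{contract}) we have $g_m\to1$ uniformly for $g\in\Omega$. As $Z_0$ is compact, the right hand side lies in $K$ for large $m$, for all $z_0$ and $g$.
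\end{proof}

Fix such an $m$. Then $K_m$ is normal in the compact open subgroup $Z_mK_m$ of $L$. Put
$$\Pi:=\Gamma_{K_m},\qquad\Pi^+:=\Gamma_{Z_mK_m},\qquad Q:=\Pi^+/\Pi\cong Z_mK_m/K_m.$$
Every chamber of $\Delta'$ has the form $x=gx_0$ with $g\in\Omega\cap U^-(F)$. We put $Z_x:=gZg^{-1}$.

\begin{lemma}\label{represent}
For every chamber $x$ of $\Delta'$, the group $Z_x(F)\cap\Pi^+$ maps onto $Q$.
\end{lemma}

\begin{proof}
Let $z\in Z_m$. By Lemma~\ref{level} the coset $zK_m$ contains $gzg^{-1}\in Z_x(F_u)$. Hence $zK_m\times K^V$ meets the adelic points of $Z_x$ outside $S$ in a non-empty open set. By strong approximation for the vector group $Z_x$, this set contains a point of $Z_x(F)$. That point lies in $\Pi^+$ and represents the coset of $z$.
\end{proof}

\paragraph{The stabilizers.}
Let $\mathfrak a$ be the augmentation ideal of $\Z[Q]$ and put $c:=(i+1)(i+2)/2$.

\begin{prop}\label{nilpotent}
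If $i<r$, then $\mathfrak a^cH^i(\Pi,M)=0$.
\end{prop}

\begin{proof}
The group $\Pi^+$ acts on $\Delta'$ and preserves types. The map in Proposition~\ref{detect} is $Q$-equivariant, so it suffices to show that $\mathfrak a^c$ annihilates $H^i_\Pi(\Delta',M)$. The skeleta of $\Delta'$ give a $Q$-equivariant spectral sequence
$$E_1^{a,b}=\prod_\sigma H^b(\Pi_\sigma,M)\Longrightarrow H^{a+b}_\Pi(\Delta',M),$$
where $\sigma$ runs through representatives of the $\Pi$-orbits of $a$-simplices.

Fix $\sigma$. Let $R$ be the unipotent radical of the corresponding parabolic subgroup, and let $x=gx_0$ be a chamber of $\Delta'$ containing $\sigma$. Then $Z_x\leq R\leq gUg^{-1}$, so $Z_x$ is central in $R$. By Lemma~\ref{represent}, each element of $Q$ is represented by some $\zeta\in Z_x(F)\cap\Pi^+$, and $\zeta$ fixes $\sigma$. Therefore $Q$ preserves the factor $H^b(\Pi_\sigma,M)$ and acts on it through conjugation by such elements $\zeta$.

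Consider the normal subgroup $N:=\Pi_\sigma\cap R(F)$ of $\Pi_\sigma$. The element $\zeta$ centralizes $N$. It normalizes $\Pi_\sigma$ and lies in $R(F)$, so its commutators with $\Pi_\sigma$ lie in $N$. Thus it also acts trivially on $\Pi_\sigma/N$. Consequently $Q$ acts trivially on the $E_2$-term of the Hochschild--Serre spectral sequence
$$H^j(\Pi_\sigma/N,H^k(N,M))\Longrightarrow H^{j+k}(\Pi_\sigma,M).$$
The resulting filtration of $H^b(\Pi_\sigma,M)$ has $b+1$ steps, so $\mathfrak a^{b+1}$ annihilates $E_1^{a,b}$. The claim follows, since $\sum_{b=0}^i(b+1)=c$.
\end{proof}

\paragraph{Conclusion.}
Let $i<r$, let $\alpha\in\tH^i$ and let $z_1,\dots,z_c\in Z(F_u)$. Since $Z(F_u)$ is a vector space over a non-archimedean local field, the $z_j$ lie in a compact subgroup $Z_0$. Choose $K$ normalized by $Z_0$ and so small that $\alpha$ comes from $H^i(\Gamma_K,M)$. Choose $m$ as in Lemma~\ref{level}.

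Regard $t$ as an element of $G(F_u)$. The class $t^m\alpha$ comes from the level $t^mKt^{-m}$, hence from $H^i(\Pi,M)$. On this group the elements $t^mz_jt^{-m}\in Z_m$ act through $Q$. By Proposition~\ref{nilpotent},
$$t^m(z_1-1)\cdots(z_c-1)\alpha=(t^mz_1t^{-m}-1)\cdots(t^mz_ct^{-m}-1)\,t^m\alpha=0.$$
The number $c$ depends only on $i$. Hence Lemma~\ref{smooth} applies to $\tH^i$, and the Main Theorem is proved. \qed

\section{The orbit space $\Gamma(I)\backslash X$ and the growth of homology}\label{quotient}

In this section $V$ is the set of primes dividing $I$. For $w\notin S$ put $K_w:=G(F_w)\cap\GL_n(\cO_w)$, where $\cO_w$ is the valuation ring of $F_w$. Let $K$ and $K^V$ be the products of these groups over $V$ and over the places outside $S\cup V$. Let $K(I)\leq K$ be the kernel of reduction modulo $I$. Then $\Gamma=\Gamma_K$ and $\Gamma(I)=\Gamma_{K(I)}$.

\paragraph{Change of level.}
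We prove part 1 of Corollary~\ref{cor:quotient}. Here $\Lambda=\Z[1/p]$ and $K(I)$ is a pro-$p$ group. So $\Gamma(I)$ acts on the contractible complex $X$ with finite $p$-groups as stabilizers, and
$$H_i(\Gamma(I)\backslash X,\Lambda)\cong H_i(\Gamma(I),\Lambda).$$
Take $M=\Q/\Lambda$. As $p$ is invertible on $M$, the transfer shows that $H^i(\Gamma(I),M)$ embeds in $\tH^i_V(M)$. For $i<r$ the group $\Gamma$ therefore acts trivially on $H^i(\Gamma(I),M)=\mathrm{Hom}(H_i(\Gamma(I),\Lambda),M)$. Homomorphisms to $M$ separate the elements of any $\Lambda$-module, so $\Gamma$ acts trivially on $H_i(\Gamma(I),\Lambda)$.

The same holds for $J$. Since $\Gamma(I)/\Gamma(J)$ is a $p$-group, $H_i(\Gamma(I),\Lambda)$ is the module of its coinvariants on $H_i(\Gamma(J),\Lambda)$. This proves part~1.

\paragraph{Comparison with $K$-theory.}
Part 2 needs two lemmas. The first is a standard comparison argument.

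\begin{lemma}\label{plus}
Let $\Pi$ be a perfect group with a normal subgroup $\Pi'$ and quotient $Q$. Let $\Phi$ be the homotopy fibre of $B\Pi^+\to BQ^+$. If $Q$ acts trivially on $H_j(\Pi',\Lambda)$ for $j<r$, then $H_j(\Pi',\Lambda)\cong H_j(\Phi,\Lambda)$ for $j<r$.
\end{lemma}

\begin{proof}
Let $E$ be the homotopy pullback of $B\Pi^+$ to $BQ$. The map $E\to B\Pi^+$ is acyclic, so $B\Pi\to E$ is a homology isomorphism. It is a map of fibrations over $BQ$ with fibres $B\Pi'$ and $\Phi$. As $BQ^+$ is simply connected, $Q$ acts trivially on the homology of $\Phi$.

Suppose that $j\leq r$ is minimal with $A:=H_j(\Phi,B\Pi';\Lambda)\neq0$. The relative Serre spectral sequence gives $A_Q=H_j(E,B\Pi;\Lambda)=0$. But $A$ is an extension of a submodule of $H_{j-1}(\Pi',\Lambda)$ by a quotient of $H_j(\Phi,\Lambda)$. Both are trivial $Q$-modules, so $A_Q\neq0$, a contradiction.
\end{proof}

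The second lemma adapts the stability argument of Nesterenko and Suslin \cite{NS}. We use van der Kallen's theorem \cite[Theorem~2.6]{vdK} that the complex of unimodular sequences in $R^n$ is $(n-2-s)$-connected if $R$ has stable rank at most $s+1$.

\begin{lemma}\label{stability}
Let $R$ have characteristic $p$. Put $s=0$ if $R$ is a finite field and $s=1$ if $R=\cO_S$. For $n\geq2$ the map $H_j(\SL_{n-1}(R),\Lambda)\to H_j(\SL_n(R),\Lambda)$ is surjective for $j\leq n-1-s$ and injective for $j\leq n-2-s$.
\end{lemma}

\begin{proof}
For $0\leq a\leq n$ let $C_a(n)$ be the free $\Lambda$-module on the sequences of $a$ vectors that extend to a basis of $R^n$. If $a=n$ and $s=1$, we admit only bases of determinant $1$. The differential is the alternating sum of the deletions. Stably free $R$-modules are free, so van der Kallen's theorem shows that $C_\bullet(n)$ is exact in degrees $a\leq n-1-s$. Hence the spectral sequence
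$$E^1_{a,j}(n)=H_j(\SL_n(R),C_a(n))$$
converges to zero in total degrees at most $n-1-s$.

The stabilizer of a sequence of length $a$ is an extension of $\SL_{n-a}(R)$ by an elementary abelian $p$-group. Thus $E^1_{a,j}(n)=H_j(\SL_{n-a}(R),\Lambda)$, except that $E^1_{n,0}(n)=\Lambda[R^\times]$ if $s=0$. For $a\leq2$ each deletion induces the stabilization map (in the exceptional case, the augmentation). So $d^1$ is the stabilization map on the column $a=1$ and is zero on the column $a=2$. The cokernel and the kernel in question are therefore $E^2_{0,j}(n)$ and $E^2_{1,j}(n)$. It remains to show that $E^2=E^\infty$.

We use induction on $n$. The claim is clear for $n\leq1$. For $n=2$ and $s=0$ the only possible higher differential has target $H_1(\SL_2(R),\Lambda)$, which vanishes because $\SL_2(R)$ is generated by elements of order $p$. In the remaining cases write $R^n=R^2\oplus R^{n-2}$ and consider the cycle
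$$\tau:=(e_1,e_2)-(e_1,e_2-e_1)+(e_2,e_2-e_1)\in C_2(2).$$
Concatenation with $\tau$ is an $\SL_{n-2}(R)$-equivariant chain map $C_a(n-2)\to C_{a+2}(n)$. Each of the three bases in $\tau$ is the image of $(e_1,e_2)$ under an element of $\SL_2(R)$, which commutes with $\SL_{n-2}(R)$. So the induced map $E^1_{a,j}(n-2)\to E^1_{a+2,j}(n)$ is $1-1+1$ times the identity. It follows that every class in $E^2_{a,j}(n)$ with $a\geq2$ comes from $E^2_{a-2,j}(n-2)$, and by induction all its higher differentials vanish. The columns $a\leq1$ support no higher differentials.
\end{proof}

Now let $\Gamma=\SL_n(\cO_S)$ with $n\geq3$. This group is perfect \cite{BMS}, and $\Gamma/\Gamma(I)=\SL_n(\cO_S/I)$. By part 1 and Lemma~\ref{plus}, in degrees $i\leq n-2$ the group $\Gamma(I)$ has the $\Lambda$-homology of the homotopy fibre $\Phi_n$ of
$$B\SL_n(\cO_S)^+\to B\SL_n(\cO_S/I)^+.$$
Both spaces are simply connected, and we localize them by inverting $p$. This does not change the $\Lambda$-homology of the fibre. It allows us to replace $\cO_S/I$ by the product of its residue fields, since the kernel of the corresponding map on $\SL_n$ is a $p$-group.

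By Lemma~\ref{stability} and Whitehead's theorem, passing from $n$ to $\infty$ is an $(n-1)$-connected map on the first space and an $n$-connected map on the second. So $\Phi_n\to\Phi(I)$ is $(n-1)$-connected after inverting $p$. This proves part 2 of Corollary~\ref{cor:quotient}. \qed

\paragraph{The number of generators.}
We turn to Corollary~\ref{cor:growth}. All implied constants below are independent of $I$ and of the prime $\ell$. The groups $H_i(\Gamma,\Z)$ and $H_i(\Gamma(I),\Z)$ are finitely generated for $i<r$, by \cite{BSe} over number fields and by \cite{BKW} over function fields.

In the number field case write $I=(N)$. We may assume $N\not\equiv2\pmod4$. Otherwise we pass to the normal subgroup $\Gamma(2N)$, which has bounded index in $\Gamma(N)$, and recover both assertions for $\Gamma(N)$ from the Hochschild--Serre spectral sequence and the transfer. We group the factors of $K$ according to the rational primes $p\mid N$ and call them $K_p$. So $K_p\leq\GL_{n'}(\Z_p)$ with $n'=n[F:\Q]$.

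The Hochschild--Serre spectral sequences of the subgroups $\Gamma_{K'}$ give, in the limit over $K'$, two spectral sequences of continuous cohomology:
\begin{equation}\label{HS}
H^a(K,\tH^b_V(M))\Longrightarrow H^{a+b}(\Gamma,M),\qquad H^a(K(I),\tH^b_V(M))\Longrightarrow H^{a+b}(\Gamma(I),M).
\end{equation}
Only the rows $b<r$ affect the total degrees below $r$. In these rows the coefficients are trivial modules by the Main Theorem.

Let $\ell$ be a prime that is not invertible in $\Lambda$. We claim that
\begin{equation}\label{local}
\dim H^a(K,\F_\ell)=O(\omega^a),\qquad\dim H^a(K(I),\F_\ell)=O(\omega^a)
\end{equation}
for each fixed $a$. By the K\"unneth formula it suffices to bound, degree by degree, the cohomology of a Sylow pro-$\ell$ subgroup of a single factor. If $\ell$ is not the residue characteristic, this subgroup is a finite linear $\ell$-group of bounded degree in another characteristic. It is monomial over the algebraic closure, so it has a subnormal series of bounded length with cyclic quotients. If $\ell=p$ is the residue characteristic, then $F$ is a number field. The Sylow subgroup then contains a congruence subgroup which is normal, uniform, and of index dividing $p^{2n'^2}$. The mod $p$ cohomology of a uniform group is an exterior algebra on as many generators as its dimension \cite{Laz}. In both cases the Hochschild--Serre spectral sequence gives the required bound, which proves (\ref{local}).

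Put $h_b:=\dim\tH^b_V(\F_\ell)$. For $b<r$ this is the dimension of $E_2^{0,b}$ in the first spectral sequence of (\ref{HS}). Considering the differentials that leave this position, we find
$$h_b\leq\dim H^b(\Gamma,\F_\ell)+\sum_{a=2}^{b+1}h_{b+1-a}\dim H^a(K,\F_\ell).$$
By induction $h_b=O(\omega^{2b})$. The second spectral sequence now gives $\dim H^i(\Gamma(I),\F_\ell)=O(\omega^{2i})$ for $i<r$. As this is uniform in $\ell$, it bounds the number of generators of $H_i(\Gamma(I),\Lambda)$.

\paragraph{The exponent of the torsion.}
The torsion of $H_i(\Gamma,\Lambda)$ is a fixed finite group. So it suffices to show that the kernel of $H_i(\Gamma(I),\Lambda)\to H_i(\Gamma,\Lambda)$ is annihilated by a positive integer of size $|\cO_S/I|^{O(1)}$.

\paragraph{Case 1: function fields.}
The group $\Gamma/\Gamma(I)$ acts trivially on $H_i(\Gamma(I),\Lambda)$. Hence the map above, followed by the transfer, is multiplication by $[\Gamma:\Gamma(I)]\leq|\cO_S/I|^{n^2}$.

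\paragraph{Case 2: number fields.}
Let $\fg$ be the Lie ring of integral matrices in the Lie algebra of $G$, regarded over $\Z$. For $p\mid N$ the factor $K_p(N)$ of $K(I)$ equals $\exp(N\fg\otimes\Z_p)$. With its congruence filtration it is a saturated equi-$p$-valued group. For such a group, the cohomology with coefficients in $\Z_p$ is that of its Lie lattice \cite[Theorem~3.1.1]{HKN}. The cochain complex of $N\fg$ is the cochain complex of $\fg$ with the differential multiplied by $N$. So the torsion in the $\Z_p$-homology of $K_p(N)$ is annihilated by $c_0N$, where $c_0$ depends only on $\fg$. Moreover, $K$ acts trivially on $H^*(K_p(N),\Q_p)=H^*(\fg,\Q_p)$, because $G$ is connected \cite{Laz}.

Put $e:=c_0N\,[K:K(I)]$. We claim that, for every prime $p$, the kernel and the cokernel of
$$H_a(K(I),\Z_p)\to H_a(K,\Z_p)$$
are annihilated by $e$. For the cokernel this follows from the transfer. If $p\nmid N$, the source vanishes for $a>0$. If $p\mid N$, the source is $H_a(K_p(N),\Z_p)$ and the map is rationally injective, so its kernel is annihilated by $c_0N$.

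Now take $M=\Q/\Z$ in (\ref{HS}). For $b<r$ the coefficients are trivial torsion modules. By the universal coefficient theorem, the restriction map between the two $E_2$-terms has kernel and cokernel annihilated by a bounded power of $e$ in these rows. Only boundedly many pages and filtration steps are involved, so the same holds for $H^i(\Gamma,\Q/\Z)\to H^i(\Gamma(I),\Q/\Z)$ if $i<r$. The cokernel of this map is dual to the kernel of $H_i(\Gamma(I),\Z)\to H_i(\Gamma,\Z)$. Since $e\leq N^{O(1)}$, this completes the proof of Corollary~\ref{cor:growth}. \qed

\end{document}
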